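\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,titlesec}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]
\let\Re\undefined \let\Im\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sN}{\mathsf N}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

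\title{\Large\textbf{INSTABILITY OF LARGE EASTWARD MODONS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.} The Larichev--Reznik modon is an explicit traveling dipole of the Charney--Hasegawa--Mima equation. Modons moving eastward were long believed to be stable. We prove that, at every eastward speed, the modon is linearly and nonlinearly unstable once its radius is sufficiently large compared with the deformation radius. The number of unstable eigenvalues tends to infinity with the radius, and the growing perturbations keep the mirror symmetry of the dipole. They are waves of negative energy, trapped in the core, which grow by emitting a wake of Rossby waves.

\section{Introduction}
This paper concerns the Charney--Hasegawa--Mima equation, that is, the quasi-geostrophic equation on the $\beta$-plane with finite deformation radius:
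\begin{equation}\label{CHM}
\partial_tq+\{\psi,q+y\}=0,\qquad q=\Delta\psi-\psi,\qquad (x,y)\in\R^2 .
\end{equation}
Here $\{f,g\}:=\nabla^\perp f\cdot\nabla g$ and $\nabla^\perp:=(-\partial_y,\partial_x)$. In these units the deformation radius is $1$, and linear Rossby waves have zonal phase speeds in $[-1,0)$. The kernel of $\nabla(1-\Delta)^{-1}$ is integrable and has the Biot--Savart singularity, so Yudovich's argument \cite{Yud} gives a unique global solution for $q(0)\in L^2\cap L^\infty$. Oddness in $y$ is preserved by the evolution.

A profile travels with velocity $(c,0)$ when $\{\psi+cy,q+y\}=0$. For every radius $a>0$ and every eastward speed $c>0$, Larichev and Reznik \cite{LR} found the solution
\begin{equation}\label{modon}
\psi_{a,c}(r,\theta)=-ca\sin\theta\times
\begin{cases}
\dfrac ra+\dfrac{p^2}{k^2}\Big(\dfrac ra-\dfrac{J_1(kr/a)}{J_1(k)}\Big), & r\le a,\\[2mm]
\dfrac{K_1(pr/a)}{K_1(p)}, & r>a,
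\end{cases}
\qquad p:=a\sqrt{1+1/c},
\end{equation}
known as the \emph{modon}. The functions $J_n,K_n$ are the usual Bessel functions, $j_{n,m}$ is the $m$-th positive zero of $J_n$, and $k$ is the unique solution of
\begin{equation}\label{match}
-\frac{J_2(k)}{kJ_1(k)}=\frac{K_2(p)}{pK_1(p)},\qquad j_{1,1}<k<j_{2,1}.
\end{equation}
The potential vorticity $q_{a,c}:=(\Delta-1)\psi_{a,c}$ is Lipschitz, odd in $y$, and decays exponentially.

Modons are a basic model of coherent structures in oceans, atmospheres and magnetized plasmas \cite{FLMR,McW}, and their stability has been debated since their discovery. Nycander \cite{Nyc} examined five published stability proofs and showed that all of them are incorrect; he also argued that westward modons are unstable to tilting. Eastward modons continued to be regarded as stable until Davies, Sutyrin and Berloff \cite{DSB} observed in simulations that slow ones lose their symmetry and break up. The responsible mode is even in $y$ and is accompanied by Rossby wave radiation. It was studied numerically in \cite{DSBS,CS}; see \cite{Crowe} for a recent account. As far as we know, neither stability nor instability has been proved for any of the solutions \eqref{modon}.

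We decide the question for large modons, in the range
\begin{equation}\label{range}
a\ge a_0,\qquad c_0\le c\le \exp(a^{1/4}),
\end{equation}
where $c_0>0$ is arbitrary. Every fixed eastward speed is therefore covered.

\begin{thm}\label{nonlinear}
For every $c_0>0$ there is $a_0$ such that all modons in the range \eqref{range} are orbitally unstable. More precisely, for each of them there exist $w_0\in C_c^\infty(\R^2)$, odd in $y$, and $b,C>0$ with the following property. For every small $\mu>0$, the solution of \eqref{CHM} with $q(0)=q_{a,c}+\mu w_0$ satisfies
\[
\inf_{\xi\in\R^2}\|\psi(t_\mu)-\psi_{a,c}(\cdot-\xi)\|_{H^1(\R^2)}\ge b\qquad\text{for some } 0<t_\mu\le C|\log\mu| .
\]
\end{thm}

The growth comes from eigenvalues of the linearization in the traveling frame,
\begin{equation}\label{lin}
\partial_tw=\cL w:=-\{\psi_{a,c}+cy,w\}-\{\phi,q_{a,c}+y\},\qquad \phi=(\Delta-1)^{-1}w .
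\end{equation}
This system conserves the energy
\begin{equation}\label{energy}
\int_{\R^2}\big(|\nabla\phi|^2+\phi^2\big)-\frac{a^2}{a^2+k^2}\int_{r<a}w^2+c\int_{r>a}w^2 ,
\end{equation}
whose spectral properties are studied in \cite{Swa}. Because $c>0$, it has infinitely many positive and infinitely many negative directions. Hence neither Arnold's method nor the index theory of \cite{LZ} applies. We regard $\cL$ as an operator on the space $L^2_{\rm odd}$ of square-integrable functions that are odd in $y$.

\begin{thm}\label{spectral}
There is a sequence of absolute constants $0<\omega_1<\omega_2<\cdots$, tending to infinity, with the following property. Given $j\ge1$ and $c_0,\varrho>0$, there are $a_0,\gamma>0$ such that, in the range \eqref{range}, $\cL$ has an eigenvalue $\lambda$ on $L^2_{\rm odd}$ with
\[
\Big|\frac{a\lambda}{1+c}-i\omega_j\Big|\le\varrho,\qquad \Re\lambda\ge\gamma a^{-3}.
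\]
In particular, the number of unstable eigenvalues tends to infinity as $a\to\infty$.
\end{thm}

Some remarks place these statements in context.
\begin{enumerate}[leftmargin=0pt,labelsep=0.5em,itemindent=2em]
\item Without the background gradient of potential vorticity the picture is the opposite. Lai, Qin and Zhan \cite{LQZ} proved that the corresponding dipoles are orbitally stable among odd data that have one sign in the upper half-plane. For the Lamb--Chaplygin dipole of the Euler equations, orbital stability under odd perturbations is proved in \cite{AC,ACJQ}, and the absence of unstable eigenvalues in \cite{LSZ,NV}. Since large $c$ corresponds to a weak background gradient, Theorem \ref{nonlinear} shows that a gradient smaller than any power of $1/a$ is enough to destabilize a large dipole.
\item Our modes are not the even mode computed in \cite{DSB,DSBS,CS}. The theorems say nothing about modons of moderate radius, and $a_0$ is not explicit.
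\item The growth of a vortex mode through the emission of waves is well known in physics, for sound waves \cite{BM} and for gravity waves \cite{Ford}. It competes with damping at critical layers \cite{SM}. Those works treat circular vortices, for which variables separate. For the modon they do not, and the trapped modes are not explicit.
\end{enumerate}

The proof proceeds as follows. Section \ref{sec:family} introduces the small parameter $\e=1/p$. As $\e\to0$, the core converges to Stern's stationary dipole \cite{Stern}, whose velocity vanishes on the boundary circle. The frequencies we look for are so low that their critical layers lie exponentially close to the separatrix. We discard a thin neighborhood of the separatrix and restore it at the end by Rouch\'e's theorem.

In Section \ref{sec:red} we write the eigenvalue problem for the stream function, in the form used by Lin \cite{LinCMP}, and replace the exterior of the core by a boundary operator. Section \ref{sec:rad} controls this operator by means of exponential weights, as in \cite{PW}, and bounds the radiated energy from below. The limiting problem has discrete imaginary spectrum (Section \ref{sec:trap}). Two of the devices used here are applied to the Lamb--Chaplygin dipole in \cite{NV}: a Dirichlet-to-Neumann condition on the circle, and the removal of the negative direction of a quadratic form by a vector coming from scaling.

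The main difficulty is to show that the trapped modes do radiate. Their coupling to the wake is a moment of their normal derivative, and this derivative is not controlled by the energy. In Section \ref{sec:flux} we show that the moment passes to the limit, and that it is nonzero for infinitely many modes. Theorem \ref{spectral} is proved in Section \ref{sec:eig}.

Theorem \ref{nonlinear} is deduced in Section \ref{sec:nonlin}. Our eigenvalues are much smaller than the Lyapunov exponent of the flow, so the criterion of \cite{BGS} is not available. We adapt instead an idea of Lin \cite{LinIMRN}: a steady planar flow stretches exponentially only on a small set.

\section{The family of eastward modons}\label{sec:family}
Put
\[
\e:=\frac1p,\qquad \beta:=\frac1{1+c},\qquad \kappa^2:=a^2+k^2,\qquad\text{so that}\quad a^2\e^2=1-\beta .
\]
We substitute $(x-ct,y)=a(x',y')$, $t'=a(1+c)t$, $\psi=cap^2\psi'$, and drop the primes. Equation \eqref{CHM} becomes
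\[
\partial_tq+\{\psi+\e^2y,\,q+\beta y\}=0,\qquad q=(\Delta-a^2)\psi .
\]
For the modon, the functions $\Psi:=\psi+\e^2y\in C^2$ and $Q:=q+\beta y$ satisfy $Q=Q'\Psi$, where
\begin{equation}\label{Psi}
\Psi=\begin{cases}k^{-2}\Big(\dfrac{J_1(kr)}{J_1(k)}-r\Big)\sin\theta,\\[2mm] \e^2\Big(r-\dfrac{K_1(r/\e)}{K_1(1/\e)}\Big)\sin\theta,\end{cases}
\qquad
Q':=\begin{cases}-\kappa^2,& r<1,\\[2mm] \beta\e^{-2},& r>1.\end{cases}
\end{equation}
The operator $\cL$ is conjugate to $a(1+c)L$, with
\begin{equation}\label{L}
Lw:=-D(w-Q'\phi),\qquad \phi=(\Delta-a^2)^{-1}w,\qquad D:=\nabla^\perp\Psi\cdot\nabla .
\end{equation}
By oddness we may work in the upper half-plane, which we divide into
\[
\Omega:=\{r<1,\ y>0\},\qquad \Gamma:=\{r=1,\ y>0\},\qquad \Omega_e:=\{r>1,\ y>0\}.
\]
Both regions are invariant under the flow, and $D$ is skew-adjoint on $L^2$ of each.

From now on $c_0$ is fixed and \eqref{range} holds with $a_0$ large. Thus $\e$ is small and
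\begin{equation}\label{param}
\tfrac12\exp(-\e^{-1/4})\le\beta\le(1+c_0)^{-1},\qquad \kappa\asymp a\asymp\e^{-1}.
\end{equation}
Up to Section \ref{sec:eig} included, constants and limits as $\e\to0$ are uniform in $\beta$. We use two further small quantities,
\[
\delta:=\exp(-\e^{-1/3}),\qquad \tau:=\exp(-2\e^{-1/4}).
\]
Note that $\tau=o(\beta\e^2)$, and that $\delta=o(\tau^m)$ for every $m$.

In the core we write
\[
h:=-\Psi=y\,g(r)=f(r)\sin\theta,\qquad d:=1-r .
\]
As $\e\to0$ we have $k\to k_0:=j_{2,1}$, and $h$ converges in $C^\infty(\overline\Omega)$ to the function $h_0$ obtained by setting $k=k_0$. We allow $\e=0$ in statements about the core, and mark that case with a subscript $0$. For all $\e\ge0$,
\begin{equation}\label{heq}
\Delta h+k^2h=y .
\end{equation}

\begin{lem}\label{core}
For small $\e\ge0$, the level sets of $h$ in $\Omega$ are closed curves, symmetric in $x$, around a single nondegenerate maximum. Moreover
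\begin{equation}\label{hsize}
h\asymp y\,d(d+\e),\qquad \frac{|\nabla h|^2}{(h+\e^2)^2}\le5\Big(\frac1{y^2}+\frac1{(d+\e)^2}\Big)+C,
\end{equation}
and the period $T(h)$ of the flow on a level set satisfies
\begin{equation}\label{period}
T(h)\le Ch^{-1/2},\qquad \e\,T(h)\le C(1+|\log h|).
\end{equation}
\end{lem}
\begin{proof}
We have $g'=J_2(kr)/(krJ_1(k))<0$ on $(0,1)$, and $g''+3g'/r+k^2g=1$. Hence $g(1)=0$ and, by \eqref{match}, $g'(1)=-\e+O(\e^2)$ and $g''(1)=1+O(\e)$. Taylor's formula gives, up to factors $1+O(d+\e)$,
\begin{equation}\label{taylor}
g\simeq d(\e+d/2),\qquad -g'\simeq-f'\simeq d+\e .
\end{equation}
This proves the first part of \eqref{hsize}, and also $|g'|/(g+\e^2/2)\le2/(d+\e)+C$. The second part follows because $|\nabla h|^2\le g^2+y^2g'^2$ and $h+\e^2\ge y(g+\e^2/2)$.

The function $tJ_1(t)/J_2(t)=4-\sum_n2t^2/(j_{2,n}^2-t^2)$ decreases on $(0,k_0)$. Therefore $J_1''=J_2/t-J_1$ changes sign exactly once on $(0,k)$, from negative to positive. The same is true of $f''=-J_1''(kr)/J_1(k)$ on $(0,1)$. Since $f'(0)>0\ge f'(1)$, the function $f$ has exactly one critical point in $(0,1)$, and $f''<0$ there. This describes the level sets.

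Along the flow $\dot r=f\cos\theta/r$, so
\[
T(h)=2\int_{\{f>h\}}\frac{r\,dr}{\sqrt{f^2-h^2}} .
\]
By nondegeneracy, $T$ is bounded when $h$ stays away from $0$. For small $h$ we take $f$ as the variable near both endpoints. Near $r=0$ we have $f'\asymp1$ and $r\asymp f$, which gives a bounded contribution. Near $r=1$ we have $\sqrt f+\e\le C|f'|$. Hence $T(h)\le C+C\int_h^1(\sqrt v+\e)^{-1}(v^2-h^2)^{-1/2}dv$, and \eqref{period} follows.
\end{proof}

Outside the core we use
\[
\Psi_e:=\e^{-2}\Psi=f_e(r)\sin\theta,\qquad D_e:=\e^{-2}D,\qquad s:=(r-1)/\e .
\]
Recall that $e^tK_n(t)$ decreases, that $te^tK_1(t)$ increases, and that $K_1\le-K_1'\le2K_1$ on $[1,\infty)$. Consequently
\begin{equation}\label{fe}
r^{-1}e^{-s}\le r-f_e\le e^{-s},\qquad (\e r)^{-1}e^{-s}\le f_e'-1\le2\e^{-1}e^{-s}.
\end{equation}
The exterior flow is thus a uniform westward stream, except in a layer of width $\e$ through which particles pass very quickly.

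\begin{lem}\label{outer}
Trajectories of $\nabla^\perp\Psi_e$ in $\Omega_e$ satisfy $\dot x\le-1+e^{-s}\le0$. Those with $\Psi_e>\delta$ also satisfy $\int_\R e^{-s}\,dt\le C\e^{2/3}$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{fe}, since $\dot x=-f_e'\sin^2\theta-r^{-1}f_e\cos^2\theta$. Moreover $\dot\theta=r^{-1}f_e'\sin\theta\ge\e^{-1}r^{-2}e^{-s}\sin\theta$. Where $r\le2$ we have $\sin\theta\ge\delta/2$, so this part of the integral is at most $4\e\int_{\sin\theta\ge\delta/2}d\theta/\sin\theta\le C\e^{2/3}$. Where $r\ge2$ we have $e^{-s}\le\e e^{-|x|}$ and $\dot x\le-1/2$.
\end{proof}

\section{Dynamics near a large modon}
We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and norm of $L^2$ on the relevant region, and by $\|\cdot\|_\Gamma$ the norm of $L^2(\Gamma)$. Forms are antilinear in the second argument, and $\fn[\phi]$ stands for $\fn[\phi,\phi]$. We fix a smooth $\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Spectral parameters will lie in a disk of fixed radius $R\ge1$, on which constants may depend.

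\subsection{Reduction to the core}\label{sec:red}
Let $X:=\{\phi\in H^1(\Omega):\phi|_{y=0}=0\}$. If $\phi\in X$ has trace $\sum\phi_n\sin n\theta$ on $\Gamma$, its decaying extension with $(1-\e^2\Delta)\phi^\flat=0$ in $\Omega_e$ and the associated Dirichlet-to-Neumann form are
\[
\phi^\flat:=\sum_{n\ge1}\phi_n\frac{K_n(r/\e)}{K_n(1/\e)}\sin n\theta,\qquad
\fn[\phi,\zeta]:=\langle\nabla\phi^\flat,\nabla\zeta^\flat\rangle+\e^{-2}\langle\phi^\flat,\zeta^\flat\rangle .
\]
Integrating $\partial_r|\phi^\flat|^2$ along rays, and using $K_n(r/\e)\le e^{-s}K_n(1/\e)$, we find
\begin{equation}\label{trace}
\|\phi\|_\Gamma^2\le\e\,\fn[\phi],\qquad \|e^{3s/4}\phi^\flat\|\le C\e^{1/2}\|\phi\|_\Gamma .
\end{equation}
Let $\cG:=(1-\e^2\Delta)^{-1}$ on $\Omega_e$, with Dirichlet conditions, and let $S:=1-\beta\cG$. Since $1-\beta\le S\le1$ and $D_e$ is skew-adjoint, $zS+D_e$ is invertible for $\Re z>0$. We define the \emph{radiation form}
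\[
\fe(z)[\phi,\zeta]:=\e^{-2}\langle(zS+D_e)^{-1}\phi^\flat,\zeta^\flat\rangle .
\]
We look for eigenvalues of $L$ of the form
\[
\lambda=z/a^2=\e^2\hat z,\qquad \hat z:=z/(1-\beta),
\]
and for $\phi,\zeta\in X$ we set
\[
\fm(z)[\phi,\zeta]:=\langle\nabla\phi,\nabla\zeta\rangle-k^2\langle\phi,\zeta\rangle+\kappa^2\langle\lambda(\lambda+D)^{-1}\phi,\zeta\rangle+\fn[\phi,\zeta]-\beta\hat z\,\fe(\hat z)[\phi,\zeta].
\]

\begin{lem}\label{reduction}
If $\Re z>0$ and $\fm(z)[\phi,\cdot]=0$ for some $\phi\in X\setminus\{0\}$, then $z/a^2$ is an eigenvalue of $L$ on $L^2_{\rm odd}$.
\end{lem}
\begin{proof}
Set $\chi:=-\kappa^2\lambda(\lambda+D)^{-1}\phi$ in $\Omega$ and $\chi:=\beta\hat z\e^{-2}(\hat zS+D_e)^{-1}\phi^\flat$ in $\Omega_e$. Extend $\phi$ to $\Omega_e$ by $\phi^\flat+\e^2\cG\chi$. Then $(\lambda+D)\chi=\lambda Q'\phi$ in both regions. Moreover $(-\Delta+a^2+Q')\phi=\chi$ weakly in the half-plane. Indeed, this holds against $H_0^1(\Omega_e)$ by construction, and against any $\zeta\in X$ extended by $\zeta^\flat$ by hypothesis. After odd reflection, $w:=(\Delta-a^2)\phi=Q'\phi-\chi$ is a nonzero element of $L^2_{\rm odd}$, and $Lw=D\chi=\lambda w$.
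\end{proof}

Let $P$ be the orthogonal projection of $L^2(\Omega)$ onto functions of $h$. If $t$ is the time along streamlines, the area element is $dt\,dh$, so $P$ is the time average. We equip $X$ with the scalar product
\[
(\phi,\zeta)_\e:=\langle\nabla\phi,\nabla\zeta\rangle+\fn[\phi,\zeta]+\kappa^2\langle P\phi,\zeta\rangle
\]
and the corresponding norm $\|\cdot\|_\e$. The limiting space is
\[
X_0:=\{\phi\in H^1_0(\Omega):P_0\phi=0\},\qquad \|\phi\|_0:=\|\nabla\phi\|.
\]

\begin{lem}\label{hardy}
Let $\phi\in X$ if $\e>0$, and let $\phi\in H_0^1(\Omega)$, $\fn:=0$ if $\e=0$. Then
\begin{gather}
\frac14\int_\Omega\Big(\frac1{y^2}+\frac1{(d+\e)^2}\Big)|\phi|^2\le\|\nabla\phi\|^2+\fn[\phi],\label{H1}\\
\|h^{-5/16}\phi\|^2\le C\big(\|\nabla\phi\|^2+\fn[\phi]\big).\label{H2}
\end{gather}
\end{lem}
\begin{proof}
The field $V:=\frac12\big((d+\e)^{-1}(x,y)-y^{-1}(0,1)\big)$ has normal component at most $1/(2\e)$ on $\Gamma$, and
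\[
\operatorname{div}V-|V|^2=\frac1{4y^2}+\frac{1-d^2}{4(d+\e)^2}+\frac3{2(d+\e)}\ge\frac1{4y^2}+\frac1{4(d+\e)^2}.
\]
Expanding $\|\nabla\phi+V\phi\|^2\ge0$ and using \eqref{trace} gives \eqref{H1}.

By \eqref{hsize} and Young's inequality, $h^{-5/8}\le Cy^{-2}+C(d(d+\e))^{-10/11}$. For $r\ge1/2$, integration along rays and \eqref{trace} give $\int_0^\pi|\phi(r,\theta)|^2d\theta\le C(d+\e)(\|\nabla\phi\|^2+\fn[\phi])$. Since $d^{-10/11}$ is integrable, \eqref{H2} follows.
\end{proof}

On a streamline of period $T$, the eigenvalues of $D$ are $2\pi in/T$, $n\in\mathbb Z$. If $|z|<R$ and $h>\delta$, then $|\lambda|T\le C\e^{2/3}\le\pi$ by \eqref{period}. Hence
\[
B=B(z):=\one_{\{h>\delta\}}(\lambda+D)^{-1}(1-P)
\]
is holomorphic in the whole disk $|z|<R$, and $\lambda B$ is self-adjoint for imaginary $z$. For $\e=0$ we put $B=B_0:=D_0^{-1}(1-P_0)$. In both cases
\begin{equation}\label{B}
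B\text{ commutes with functions of }h,\qquad \|h^{1/2}Bu\|\le C\|u\|.
\end{equation}
Together with \eqref{H2} and H\"older's inequality, this yields
\begin{equation}\label{Bcpt}
|\langle B\phi,\zeta\rangle|\le C\|h^{-1/4}\phi\|\,\|h^{-1/4}\zeta\|,\qquad \|h^{-1/4}\phi\|\le C\|\phi\|_\e^{4/5}\|\phi\|^{1/5}.
\end{equation}

\subsection{The radiation form}\label{sec:rad}
Up to a negligible error, $\fe$ also extends across the imaginary axis.

\begin{lem}\label{continuation}
There are forms $\fe_\delta(z)$, holomorphic in $|z|<R$, such that
\begin{align}
|\fe_\delta(z)[\phi,\zeta]|&\le C\e^{-1/3}\|\phi\|_\Gamma\|\zeta\|_\Gamma\le C\e^{2/3}\fn[\phi]^{1/2}\fn[\zeta]^{1/2},\label{e1}\\
|(\fe-\fe_\delta)(z)[\phi,\zeta]|&\le\delta^{1/9}\fn[\phi]^{1/2}\fn[\zeta]^{1/2}\qquad\text{if }\Re z>\tau.\label{e2}
\end{align}
\end{lem}
\begin{proof}
Let $N:=10R$. Operator norms in this proof refer to the weighted norm $\|e^{Nx}u\|$. An energy estimate gives $\|\cG\|\le(1-\e^2N^2)^{-1}\le9/8$ and $\|e^{Nx}\cG u\|_{H^1}\le C\e^{-1}\|e^{Nx}u\|$.

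On each streamline, $\cR:=(z+D_e)^{-1}$ has the kernel $e^{-z(t-t')}\one_{t>t'}$. Let $\Sigma:=\{\Psi_e\le\delta\}$, and let $\cR_\delta$ be given by this kernel outside $\Sigma$ and by $0$ on $\Sigma$. By Lemma \ref{outer}, $x(t)-x(t')\le-(t-t')+C\e^{2/3}$ outside $\Sigma$. The kernel of $e^{Nx}\cR_\delta e^{-Nx}$ is therefore bounded by $2e^{-9R(t-t')}\one_{t>t'}$ for all $|z|<R$. Thus $\cR_\delta$ is holomorphic and $\|z\cR_\delta\cG\|\le1/4$. Hilbert--Schmidt bounds on each streamline and Lemma \ref{outer} give
\[
\|\cR_\delta e^{-s/2}\|+\|e^{-s/2}\cR_\delta\|\le C\e^{1/3},\qquad \|e^{-s/2}\cR_\delta e^{-s/2}\|\le C\e^{2/3}.
\]
Define $\fe_\delta(z)[\phi,\zeta]:=\e^{-2}\langle\mathcal T\phi^\flat,\zeta^\flat\rangle$, where
\[
\mathcal T:=(1-\beta z\cR_\delta\cG)^{-1}\cR_\delta=\cR_\delta+\beta z\cR_\delta\cG(1-\beta z\cR_\delta\cG)^{-1}\cR_\delta .
\]
Then $\|e^{-s/2}\mathcal Te^{-s/2}\|\le C\e^{2/3}$. Since $|x|\le1+\e s$, estimate \eqref{e1} follows from \eqref{trace}.

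Now let $\Re z>\tau$. As $\dot x\le0$, we have $\|\cR\|\le1/\tau$. The set $\Sigma$ lies in $\{y\le\sqrt\delta\}\cup\{r\le1+\sqrt\delta\}$, so the trace inequality on lines and circles gives $\|\one_\Sigma v\|\le C\delta^{1/4}\|v\|_{H^1(\Omega_e)}$. Hence $\|\one_\Sigma\cG\|\le C\e^{-1}\delta^{1/4}$ and
\[
\|e^{Nx}\one_\Sigma\phi^\flat\|\le\|\one_\Sigma\phi^\flat\|^{1/2}\|e^{2Nx}\phi^\flat\|^{1/2}\le C\delta^{1/8}\fn[\phi]^{1/2}.
\]
Because $\cR-\cR_\delta=\cR\one_\Sigma$, we may replace $\cR_\delta$ by $\cR$ in $\mathcal T$. The Neumann series still converges, and the form changes by at most $C\e^{-3}\tau^{-1}\delta^{1/8}\fn[\phi]^{1/2}\fn[\zeta]^{1/2}$.

It remains to see that the new form is $\fe(z)$. For real $z$, the operator $\beta z\cR\cG$ has norm at most $\beta<1$ on unweighted $L^2$. The same series then converges there to $(zS+D_e)^{-1}$. The identity extends to $\{\Re z>\tau,\ |z|<R\}$ by analyticity.
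\end{proof}

We can now define the truncated form, holomorphic for $|\hat z|<R$:
\begin{equation}\label{mdelta}
\fm_\delta(z)[\phi,\zeta]:=(\phi,\zeta)_\e-k^2\langle\phi,\zeta\rangle+\kappa^2\lambda\langle B\phi,\zeta\rangle-\beta\hat z\,\fe_\delta(\hat z)[\phi,\zeta].
\end{equation}
Here $\kappa^2\lambda=(1+k^2/a^2)z$. By \eqref{H2}, the part of the core that has been dropped contributes at most $C\kappa^2\tau^{-1}\delta^{5/16}\|\phi\|_\e\|\zeta\|_\e$ when $\Re z>\tau$. Therefore
\begin{equation}\label{mdiff}
|(\fm-\fm_\delta)(z)[\phi,\zeta]|\le C\delta^{1/9}\|\phi\|_\e\|\zeta\|_\e\qquad\text{if }\Re z>\tau .
\end{equation}

For imaginary $z$, only the last term of \eqref{mdelta} fails to be Hermitian. The next lemma, a form of Fermi's golden rule, bounds its effect from below. Fix once and for all a real, nonzero $\Theta\in C_c^\infty((\frac14,\frac12))$, and define on $\Gamma$
\[
\zeta_*(\theta):=\Theta(\sin\theta)/\sin\theta .
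\]

\begin{lem}\label{golden}
For real $|\omega|\le R/2$ and $\phi\in X$,
\[
\Re\fe_\delta(i\omega)[\phi]\ge C^{-1}\e^2\,|\fn[\phi,\zeta_*]|^2-C\e^{5/3}\,\fn[\phi].
\]
\end{lem}
\begin{proof}
Let $z:=\e+i\omega$. By \eqref{e1}, Cauchy's estimate and \eqref{e2}, $\fe_\delta(i\omega)[\phi]$ differs from $\fe(z)[\phi]$ by at most $C\e^{5/3}\fn[\phi]$. With $u:=(zS+D_e)^{-1}\phi^\flat$ we have
\begin{equation}\label{dual}
\Re\fe(z)[\phi]=\e^{-1}\langle Su,u\rangle\ge(1-\beta)\e^{-1}\|u\|^2,\qquad \langle\phi^\flat,\eta\rangle=\langle u,(\bar zS-D_e)\eta\rangle
\end{equation}
for every $\eta\in H_0^1(\Omega_e)$. In view of \eqref{trace}, it suffices to find $\eta$ with
\begin{equation}\label{quasi}
\|(\bar zS-D_e)\eta\|\le C\e^{1/2},\qquad \langle\phi^\flat,\eta\rangle=\e^2\fn[\phi,\zeta_*]+O(\e^2\|\phi\|_\Gamma).
\end{equation}
We take a long wave packet carried by the streamlines that meet the boundary layer:
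\[
\eta:=\Theta'(\Psi_e)\,e^{i(1-\beta)\omega\xi-\e|\xi|},\qquad \xi:=\vartheta(8y-5)\big(x-\operatorname{sgn}(x)\sqrt{1-y^2}\big).
\]
The function $\xi$, taken to be $0$ for $y\ge7/8$, is smooth on $\overline{\Omega_e}$ and vanishes on $\Gamma$. Its derivatives grow at most linearly, and $|\xi|\le C\e s$, $|\partial_\theta\xi|\le Cr^2\e s$. By \eqref{fe},
\[
D_e\xi=-\partial_x\xi+\{\Psi_e-y,\xi\}=-\partial_x\xi+O(e^{-s/2}).
\]
On the support of $\eta$, either $y\le3/4$ and $\partial_x\xi=1$, or $s\le\log3$. Hence $\nabla\xi$ is bounded and $D_e\xi=-1+O(e^{-s/2})$ there. Using \eqref{fe} again, we get
\[
\|\eta\|+\|\nabla\eta\|\le C\e^{-1/2},\qquad \|(i(1-\beta)\omega+D_e)\eta\|\le C\e^{1/2}.
\]
Since $S=1-\beta+\beta(1-\cG)$ and $\|(1-\cG)\eta\|\le\e\|\nabla\eta\|$, the first part of \eqref{quasi} follows.

For the second part, let $\eta_0(s,\theta):=\Theta'((1-e^{-s})\sin\theta)$. By \eqref{fe}, $|\eta-\eta_0|\le C\e s$. The function
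\[
Z(s,\theta):=\frac12\int_0^\infty\big(e^{-|s-s'|}+e^{-s-s'}\big)\eta_0(s',\theta)\,ds'
\]
is bounded together with its derivatives, and vanishes near $\theta=0,\pi$. It satisfies $Z-Z_{ss}=\eta_0$, $Z_s(0,\cdot)=0$ and $Z(0,\cdot)=\zeta_*$. Thus $(1-\e^2\Delta)Z=\eta+O(\e(1+s))$, while Green's formula gives $\langle\phi^\flat,(1-\e^2\Delta)Z\rangle=\e^2\fn[\phi,\zeta_*]$. Finally, $\int(1+s)|\phi^\flat|\le C\e\|\phi\|_\Gamma$ by \eqref{trace}.
\end{proof}

\subsection{The trapped modes}\label{sec:trap}
The limit of $\fm_\delta(z)$ will be the form $\fa+z\fb$ on $X_0$, where
\[
\fa[\phi,\zeta]:=\langle\nabla\phi,\nabla\zeta\rangle-k_0^2\langle\phi,\zeta\rangle,\qquad \fb[\phi,\zeta]:=\langle B_0\phi,\zeta\rangle .
\]
The form $\fb$ is skew-Hermitian, and it is compact by \eqref{Bcpt}. If $\eta\in C^\infty(\overline\Omega)$ and $D_0\eta\in H^1_0(\Omega)$, then $D_0\eta\in X_0$ and
\begin{equation}\label{bD}
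\fb[D_0\eta,\zeta]=\langle\eta,\zeta\rangle\qquad(\zeta\in X_0).
\end{equation}
An example is $e_0:=D_0y=-\partial_xh_0$, which is a multiple of $J_2(k_0r)\sin2\theta$.

\begin{lem}\label{limit}
The functions $D_0\eta$, $\eta\in C_c^\infty(\Omega)$, are dense in $X_0$. The form $\fa$ is nonnegative on $X_0$, and its null space is $\C e_0$.
\end{lem}
\begin{proof}
Multiplication by Lipschitz functions of $h_0$ preserves $X_0$. Given $\phi\in X_0$, multiply it by $1-\vartheta(h_0/\nu)$ and by $\vartheta(\log\rho/\log\nu)$, where $\rho:=(\max h_0-h_0)^{1/2}$. As $\nu\to0$, the product converges to $\phi$ in $H^1$. This follows from \eqref{hsize} and \eqref{H1} near $\partial\Omega$, and from the planar Hardy inequality with weight $(\rho\log\rho)^{-2}$ near the maximum. We then mollify in action-angle coordinates. The result is smooth, is supported in a compact annulus, and has zero mean in the angle. Hence it equals $D_0\eta$ with $\eta\in C_c^\infty(\Omega)$.

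The Dirichlet eigenvalues of $\Omega$ are $j_{n,m}^2$ with $n,m\ge1$. By the interlacing of Bessel zeros, $\fa$ has exactly one negative direction on $H_0^1(\Omega)$, and its kernel is $\C e_0$. Consider the scaling vector $v:=r\partial_rh_0-3h_0$. It lies in $H_0^1(\Omega)$ because $\nabla h_0=0$ on $\Gamma$, and \eqref{heq} gives $(-\Delta-k_0^2)v=2k_0^2h_0$. Consequently
\[
\fa[v]=-8k_0^2\|h_0\|^2<0,\qquad \fa[v,\phi]=0\quad(\phi\in X_0).
\]
On the $\fa$-orthogonal complement of $v$, which contains $X_0$, the form $\fa$ is therefore nonnegative and vanishes only on $\C e_0$.
\end{proof}

By \eqref{bD}, $\fb$ has trivial kernel. Hence $Y:=\{\phi\in X_0:\fb[e_0,\phi]=0\}$ has codimension one, and we can fix a real $\eta^\circ\in C_c^\infty(\Omega)$ with $\zeta^\circ:=D_0\eta^\circ\notin Y$. Also $e_0\in Y$, since $\langle y,e_0\rangle=0$.

The form $\fa$ is a compact perturbation of the scalar product of $X_0$, so by Lemma \ref{limit} it is an equivalent scalar product on $Y/\C e_0$. On this quotient $\fb$ defines a compact skew-adjoint operator $\cK$. Each class has exactly one representative $\phi$ for which $\fa[\cK\phi,\zeta^\circ]=\fb[\phi,\zeta^\circ]$, and this representative depends continuously on the class. We identify the quotient with the space $\cY$ of such representatives. Then
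\begin{equation}\label{K}
\fa[\cK\phi,\zeta]=\fb[\phi,\zeta]\qquad(\phi\in\cY,\ \zeta\in X_0).
\end{equation}
Conversely, testing with $e_0$, with $Y$ and with $\zeta^\circ$ shows that for $u\in Y$ and $\phi\in X_0$,
\begin{equation}\label{Kconv}
\fa[u,\cdot]=\fb[\phi,\cdot]\ \text{ on }X_0\quad\Longrightarrow\quad \phi\in\cY\ \text{ and }\ u-\cK\phi\in\C e_0 .
\end{equation}
By \eqref{K}, $\cK$ is injective. Thus $\cY$ is the $\fa$-orthogonal sum of the finite-dimensional spaces of \emph{trapped modes}
\[
E_\omega:=\ker(\cK-i/\omega)=\{\phi\in X_0:(\fa+i\omega\fb)[\phi,\cdot]=0\},
\]
where $\omega$ runs over a subset of $\R\setminus\{0\}$ without finite accumulation points.

\subsection{Coupling to the wake}\label{sec:flux}
To apply Lemma \ref{golden} we need the limit of $\fn[\phi,\zeta_*]$, for which the energy gives only the bound $C\e^{-1/2}\|\phi\|_\e$. We study solutions $\phi\in X$ of
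\begin{equation}\label{forced}
(\phi,\zeta)_\e-\beta\hat z\,\fe_\delta(\hat z)[\phi,\zeta]=\langle F,\zeta\rangle\qquad(\zeta\in X).
\end{equation}
For $\e=0$ this is understood as $\phi\in X_0$ and $\langle\nabla\phi,\nabla\zeta\rangle=\langle F,\zeta\rangle$ for all $\zeta\in X_0$. Set
\[
W:=(h+\e^2)^{-1},\qquad \cN_\alpha:=\|\phi\|_\e+\|W^\alpha h^{5/16}F\| .
\]

\begin{lem}\label{weighted}
For $0\le\alpha\le1/5$, solutions of \eqref{forced} satisfy $\|W^\alpha\phi\|_\e+\|W^\alpha\nabla\phi\|\le C\cN_\alpha$.
\end{lem}
\begin{proof}
Let $\e>0$ and $u:=W^\alpha\phi$, and test with $W^{2\alpha}\phi$. The weight commutes with $P$ and is constant on $\Gamma$. Taking real parts and using \eqref{e1} and \eqref{H2}, we get
\[
(1-C\e^{2/3})\|u\|_\e^2-\alpha^2\|uW\nabla h\|^2\le C\cN_\alpha\|u\|_\e .
\]
By \eqref{hsize} and \eqref{H1}, $\|uW\nabla h\|^2\le20\|u\|_\e^2+C\|u\|^2$. By \eqref{H2}, $\|u\|\le C\|\phi\|_\e$. Since $20\alpha^2\le4/5$, this bounds $\|u\|_\e$, and then also $W^\alpha\nabla\phi=\nabla u+\alpha uW\nabla h$. For $\e=0$, use the weight $(h+\nu)^{-1}$ and let $\nu\to0$.
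\end{proof}

When $F$ contains a term $Bu$, we apply this lemma twice, with the help of
\begin{equation}\label{boot}
\|W^{1/8}h^{5/16}Bu\|\le C\|u\|_\e,\qquad \|W^{1/5}h^{5/16}Bu\|\le C\|W^{1/8}u\|_\e .
\end{equation}
Both bounds follow from \eqref{B}, \eqref{H2} and $Wh\le1$.

For $n\ge n_0$, with $n_0$ large, the functions
\[
\zeta_n:=\zeta_*(\theta)\,\vartheta(2^nh)\,\one_{\{r>1/2\}}
\]
are smooth extensions of $\zeta_*$ that concentrate on $\Gamma$. For $\e=0$ we define
\[
\ell(\phi):=\lim_{n\to\infty}\langle\nabla\phi,\nabla\zeta_n\rangle
\]
whenever the limit exists. If $\phi\in C^\infty(\overline\Omega)$, then $\ell(\phi)=\int_\Gamma\zeta_*\,\partial_r\phi$.

\begin{lem}\label{flux}
Let $\phi$ solve \eqref{forced} with $\cN_{1/5}<\infty$.
\begin{enumerate}[label=(\roman*)]
\item If $\e=0$, then $\ell(\phi)$ exists and $|\ell(\phi)|\le C\cN_{1/5}$.
\item If $\e>0$, $n\ge n_0$ and $2^{-n}\ge\e^4$, then
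$\big|\fn[\phi,\zeta_*]+\langle\nabla\phi,\nabla\zeta_n\rangle\big|\le C(2^{-n/30}+\e^{1/20})\,\cN_{1/5}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $H_n:=2^{-n}+\e^2$. On the support of $\zeta_n$ we have $h\asymp d(d+\e)$, $W^{-1}\asymp(d+\e)^2$ and $d\le C2^{-n/2}$. Hence $W^{-2/5}h^{-5/8}\le Cd^{-5/8}$ there, and
\begin{equation}\label{Fzeta}
|\langle F,\zeta_n\rangle|\le C2^{-3n/32}\cN_{1/5}.
\end{equation}
The main step is to show that $\zeta:=\zeta_n-\zeta_{n+1}$ satisfies
\begin{equation}\label{shell}
|\langle\nabla\phi,\nabla\zeta\rangle|\le CH_n^{1/30}\cN_{1/5}.
\end{equation}
We do so by cancelling the streamline averages of $\zeta$ with a corrector placed near the corner $(1,0)$.

Since $\dot\theta=|f'(r)|\sin\theta/r$ near $\Gamma$, the integral of $\zeta$ over a streamline is
\[
I(h):=\oint\zeta\,dt=\big(\vartheta(2^nh)-\vartheta(2^{n+1}h)\big)\int_0^\pi\frac{\zeta_*(\theta)\,r\,d\theta}{|f'(r)|\sin\theta},
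\]
where $r$ is the solution near $1$ of $f(r)\sin\theta=h$. By \eqref{taylor}, $|f'|\asymp H_n^{1/2}$ in this integral. Therefore
\[
|I|+2^{-n}|I'|\le CH_n^{-1/2}.
\]
In a small fixed square $\{0<d,\theta<d_1\}$, the function $h$ increases in both $d$ and $\theta$. Every streamline with small $h$ thus crosses the sector $\{d\le\theta\le2d\}$ of this square exactly once, with $\theta/d$ increasing. Define
\[
\varsigma:=-I(h)\,D\big(\vartheta(\theta/d)\big)
\]
in the square, and $\varsigma:=0$ elsewhere. Then $\varsigma\in C_c^\infty(\Omega)$ and $\oint\varsigma\,dt=I(h)$, so that $P(\zeta-\varsigma)=0$.

On the support of $\varsigma$ we have $d\asymp\theta\asymp\rho$, where $\rho^2(\rho+\e)=2^{-n}$. There $|\nabla h|\le C\rho(\rho+\e)$ and $|\nabla^2h|\le C(\rho+\e)$, whence $|\nabla\varsigma|\le CH_n^{-1/2}(\rho+\e)/\rho$. The support has area at most $C\rho^2$, and $(\rho+\e)^3\le CH_n$. Consequently
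\[
\|\nabla\varsigma\|\le CH_n^{-1/6}.
\]
Testing \eqref{forced} with $\zeta-\varsigma$ gives $\langle\nabla\phi,\nabla\zeta\rangle=\langle\nabla\phi,\nabla\varsigma\rangle-\langle F,\varsigma\rangle+\langle F,\zeta\rangle$. On the support of $\varsigma$ we have $W^{-1}\asymp H_n$. By Lemma \ref{weighted} and \eqref{H2}, the first two terms are bounded by $CH_n^{1/5-1/6}\cN_{1/5}$. Together with \eqref{Fzeta}, this proves \eqref{shell}. Summing over $n$ gives (i).

For (ii), let $n_1$ be the largest integer with $2^{-n_1}\ge\e^4$. Summing \eqref{shell} from $n$ to $n_1-1$ costs at most $C(2^{-n/30}+\e^{1/15}|\log\e|)\cN_{1/5}$. It remains to test \eqref{forced} with $\zeta_{n_1}$. This function is supported in $\{d\le C\e^3\}$, so
\[
\kappa^2|\langle P\phi,\zeta_{n_1}\rangle|\le C\kappa\e^{3/2}\|\phi\|_\e\le C\e^{1/2}\|\phi\|_\e .
\]
The radiation term is at most $C\e^{1/6}\|\phi\|_\e$ by \eqref{e1} and \eqref{trace}, and the forcing is controlled by \eqref{Fzeta}.
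\end{proof}

\begin{lem}\label{coupled}
There are infinitely many $\omega>0$ such that $\ell$ does not vanish identically on $E_\omega$.
\end{lem}
\begin{proof}
For $u\in\cY$, the function $\cK u$ solves \eqref{forced} with $\e=0$ and $F=k_0^2\cK u+B_0u$. By \eqref{boot} and Lemma \ref{weighted}, $\|W^{1/8}\cK u\|_0\le C\|u\|_0$. A second use of \eqref{boot} and Lemma \ref{flux}(i) then show that $\ell\circ\cK^2$ is a bounded functional on $\cY$. In particular, $\ell$ is defined on every $E_\omega$.

Suppose the statement is false. Since $\overline{E_\omega}=E_{-\omega}$, the functional $\ell$ then vanishes on all but finitely many eigenspaces of $\cK$. Expanding $u$ in eigenvectors, we obtain
\begin{equation}\label{absurd}
|\ell(\cK^2u)|\le C\,\fa[\cK^2u]^{1/2}\qquad(u\in\cY).
\end{equation}

Let $\mathcal S$ be the space of functions $D_0\eta$ with $\eta\in C^\infty(\overline\Omega)$ vanishing near $y=0$. Since $\nabla h_0=0$ on $\Gamma$, we have $\mathcal S\subset X_0$. If $\phi\in\mathcal S$, then $\phi_1:=D_0(-\Delta-k_0^2)\phi$ also lies in $\mathcal S$, and $\fa[\phi,\cdot]=\fb[\phi_1,\cdot]$ by \eqref{bD}. Applying \eqref{Kconv} twice gives $\mathcal S\cap Y\subset\cK^2\cY+\C e_0$. Moreover $\ell(e_0)=0$, because $e_0$ is odd in $x$ and $\zeta_*$ is even. Hence \eqref{absurd} implies $|\ell(\phi)|\le C\|\nabla\phi\|$ on $\mathcal S\cap Y$.

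To contradict this, take $\eta_\nu:=\cos\theta\,\Theta'(\sin\theta)\,\vartheta(d/\nu)$. Since $f_0=d^2/2+O(d^3)$, we have $\|\nabla D_0\eta_\nu\|\le C\nu^{1/2}$, and $\partial_rD_0\eta_\nu=-\sin\theta\,\partial_\theta\eta_\nu$ on $\Gamma$. Therefore
\[
\ell(D_0\eta_\nu)=\int_0^\pi\cos^2\theta\,\Theta'(\sin\theta)^2\,d\theta>0,
\]
independently of $\nu$. Adding a multiple of $\zeta^\circ$ of size $O(\nu^{1/2})$ puts this function in $\mathcal S\cap Y$ without changing $\ell$. Letting $\nu\to0$ gives the contradiction.
\end{proof}

The frequencies $\omega_j$ of Theorem \ref{spectral} are those of Lemma \ref{coupled}, in increasing order. Their definition involves neither $a$ nor $c$.

\subsection{The unstable eigenvalues}\label{sec:eig}
Fix $j$. Put $z_0:=i\omega_j$, $E:=E_{\omega_j}$ and $m:=\dim E$, and let $\Pi$ be the $L^2(\Omega)$-orthogonal projection onto $E$.

The form $\fa+z_0\fb$ is Hermitian with kernel $E$. Adding $\langle\Pi\cdot,\cdot\rangle$ makes it injective, as one sees by testing with $E$, and hence invertible by the Fredholm alternative. Thus, for $z$ in a small closed disk $\mathbb B$ centered at $z_0$ and for $v\in E$, there is a unique $\phi_0(z,v)\in X_0$ with
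\begin{equation}\label{aux0}
(\fa+z\fb)[\phi_0,\zeta]+\langle\Pi\phi_0,\zeta\rangle=\langle v,\zeta\rangle\qquad(\zeta\in X_0).
\end{equation}
We choose $R$ so that $|\hat z|\le R/2$ on $\mathbb B$.

\begin{lem}\label{convergence}
For small $\e$, the form $\fm_\delta(z)+\langle\Pi\cdot,\cdot\rangle$ is invertible on $(X,\|\cdot\|_\e)$, uniformly in $\e$ and $z\in\mathbb B$. Let $\phi_\e(z,v)$ be the solution of
\begin{equation}\label{aux}
\fm_\delta(z)[\phi_\e,\zeta]+\langle\Pi\phi_\e,\zeta\rangle=\langle v,\zeta\rangle\qquad(\zeta\in X).
\end{equation}
If $\e\to0$, $z_\e\to z$ and $v_\e\to v$, then $\phi_\e(z_\e,v_\e)\rightharpoonup\phi_0(z,v)$ in $H^1(\Omega)$.
\end{lem}
\begin{proof}
Consider any sequence with $\e\to0$, $z_\e\to z$ and $\|\phi_\e\|_\e\le C$. Along a subsequence, $\phi_\e\to\phi$ weakly in $H^1$ and strongly in $L^2$. The trace of $\phi$ vanishes by \eqref{trace}. For continuous $G$ we have $\langle\phi_\e,G(h)\rangle=\langle P\phi_\e,G(h)\rangle\to0$. Hence $\phi\in X_0$.

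For $\eta\in C_c^\infty(\Omega)$, the test function $D\eta$ has zero trace and $PD\eta=0$. It converges smoothly to $D_0\eta$, and
\[
\langle B\phi_\e,D\eta\rangle=-\langle(1-P)\phi_\e,\eta\rangle+\lambda\langle B\phi_\e,\eta\rangle\longrightarrow-\langle\phi,\eta\rangle=\fb[\phi,D_0\eta].
\]
Thus $\fm_\delta(z_\e)[\phi_\e,D\eta]\to(\fa+z\fb)[\phi,D_0\eta]$. By the density in Lemma \ref{limit}, we can pass to the limit in \eqref{aux} for bounded sequences of solutions or of approximate solutions.

For each small $\e$, the form in \eqref{aux} is coercive up to a compact term, by \eqref{e1} and \eqref{Bcpt}. If uniform invertibility failed, there would therefore be approximate solutions with $v=0$ and $\|\phi_\e\|_\e=1$. Their weak limit solves \eqref{aux0} with $v=0$, so it vanishes. Testing with $\phi_\e$ and using \eqref{e1} and \eqref{Bcpt} then gives $\|\phi_\e\|_\e\to0$, which is absurd. The last claim now follows from uniqueness in \eqref{aux0}.
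\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}]
\emph{Step 1: a matrix equation.} For $\e\ge0$, define $\sN_\e(z):E\to E$ by
\[
\sN_\e(z)v:=i\big(\Pi\phi_\e(z,v)-v\big).
\]
These matrices are holomorphic in $z$, and $\sN_\e\to\sN_0$ uniformly on $\mathbb B$ by Lemma \ref{convergence}. We have $\phi_0(z_0,v)=v$, so $\sN_0(z_0)=0$. Differentiating \eqref{aux0} with $\zeta=v'\in E$ shows that $\mathsf A:=\sN_0'(z_0)$ satisfies
\[
\langle\mathsf Av,v'\rangle=-i\fb[v,v']=\omega_j^{-1}\fa[v,v'].
\]
Thus $\mathsf A$ is positive definite. Shrinking $\mathbb B$, we may assume that $z_0$ is the only zero of $\det\sN_0$; its order is $m$. Then $\det\sN_\e$ has exactly $m$ zeros $z_1,\dots,z_m$ in $\mathbb B$, counted with multiplicity, and they tend to $z_0$.

\emph{Step 2: the sign on the imaginary axis.} Put $\gamma_\e:=\beta\e^2$. Let $\e\to0$, let $\omega_\e\to\omega_j$ be real, and let $v_\e\to v$ in $E$. The function $\phi:=\phi_\e(i\omega_\e,v_\e)$ solves \eqref{forced} with
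\[
F=k^2\phi+v_\e-\Pi\phi-\kappa^2\lambda B\phi .
\]
By \eqref{boot} and Lemma \ref{weighted}, first $\cN_{1/8}$ and then $\cN_{1/5}$ are bounded. Since $W=\e^{-2}$ on $\Gamma$, Lemma \ref{weighted} gives $\fn[\phi]\le C\e^{4/5}$. Moreover $\phi\rightharpoonup v$. Letting first $\e\to0$ and then $n\to\infty$ in Lemma \ref{flux}(ii), we find $\fn[\phi,\zeta_*]\to-\ell(v)$.

The imaginary part of \eqref{aux} with $\zeta=\phi$ reads
\[
\Re\langle\sN_\e(i\omega_\e)v_\e,v_\e\rangle=-\beta\hat\omega_\e\Re\fe_\delta(i\hat\omega_\e)[\phi],\qquad \hat\omega_\e:=\omega_\e/(1-\beta).
\]
As $5/3+4/5>2$, Lemma \ref{golden} provides a fixed $\gamma_0>0$ with
\begin{equation}\label{sign}
\Re\langle\sN_\e(i\omega_\e)v_\e,v_\e\rangle\le-\gamma_\e\big(\gamma_0|\ell(v)|^2-o(1)\big).
\end{equation}

\emph{Step 3: one zero moves to the right.} Define the Hermitian matrix $\mathsf B$ by
\[
\langle\mathsf Bv,v\rangle=\gamma_0|\ell(v)|^2-\nu\|v\|^2 .
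\]
Since $\ell\ne0$ on $E$, we can fix $\nu>0$ so that $\tr(\mathsf A^{-1}\mathsf B)>0$. Let $\tilde\sN:=\sN_\e+\gamma_\e\mathsf B$. Its determinant also has $m$ zeros $\tilde z_l$ in $\mathbb B$, and they tend to $z_0$.

These zeros lie in the right half-plane for small $\e$. Indeed, if $\tilde\sN(\tilde z_l)v_\e=0$ and $\|v_\e\|=1$, then
\[
0=\Re\langle\tilde\sN(i\Im\tilde z_l)v_\e,v_\e\rangle+\big(\langle\mathsf Av_\e,v_\e\rangle+o(1)\big)\Re\tilde z_l .
\]
By \eqref{sign} and compactness of the unit sphere of $E$, the first term is at most $-\gamma_\e(\nu-o(1))$. Hence $\Re\tilde z_l>0$.

By the argument principle and an integration by parts,
\[
\sum_lz_l-\sum_l\tilde z_l=-\frac1{2\pi i}\oint_{\partial\mathbb B}\log\det\big(1-\gamma_\e\tilde\sN^{-1}\mathsf B\big)\,dz
=\gamma_\e\big(\tr(\mathsf A^{-1}\mathsf B)+o(1)\big),
\]
because $\sN_0^{-1}$ has residue $\mathsf A^{-1}$ at $z_0$. Consequently one of the zeros, say $z_1$, satisfies $\Re z_1\ge2\gamma_1\gamma_\e$ for a fixed $\gamma_1>0$.

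\emph{Step 4: removing the truncation.} By the minimum modulus principle, $|\det\sN_\e(z)|\ge C^{-1}\prod_l|z-z_l|$ on $\mathbb B$. Choose a disk $\mathbb B'$ centered at $z_1$, of radius at most $\gamma_1\gamma_\e$, whose boundary has distance at least $C^{-1}\gamma_\e$ from every $z_l$. Then $\Re z\ge\gamma_1\gamma_\e>\tau$ on $\mathbb B'$, and $|\det\sN_\e|\ge\tau^m$ on $\partial\mathbb B'$.

By \eqref{mdiff} and Lemma \ref{convergence}, problem \eqref{aux} remains uniquely solvable on $\mathbb B'$ when $\fm_\delta$ is replaced by $\fm$. The resulting matrix differs from $\sN_\e$ by $O(\delta^{1/9})=o(\tau^m)$. By Rouch\'e's theorem it has a null vector $v\ne0$ at some $z\in\mathbb B'$. The corresponding $\phi$ satisfies $\Pi\phi=v$, and hence $\fm(z)[\phi,\cdot]=0$.

By Lemma \ref{reduction}, $(1+c)z/a$ is an eigenvalue of $\cL$. Here $z\to i\omega_j$ as $\e\to0$, and
\[
\frac{1+c}a\Re z\ge\frac{\gamma_1\e^2}{a}=\frac{\gamma_1(1-\beta)}{a^3}\ge\frac{\gamma_1c_0}{1+c_0}\,a^{-3}.\qedhere
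\]
\end{proof}

\subsection{Nonlinear instability}\label{sec:nonlin}
We now fix a modon to which Theorem \ref{spectral} applies, and we let constants depend on it. We keep the rescaled variables and work on the whole plane.

\begin{lem}\label{split}
For $0<\rho\le1$, every $\varphi\in H^1(\R^2)$ can be written as $\varphi_1+\varphi_2$, with
\[
\|\varphi_1\|\le C\rho^{1/8}\|\varphi\|_{H^1},\qquad \|\nabla e^{tD}\varphi_2\|\le C(1+|t|)\rho^{-2}\|\varphi\|_{H^1}\quad(t\in\R).
\]
\end{lem}
\begin{proof}
The field $U:=\nabla^\perp\Psi$ is bounded in $C^1$, and $|U|$ is bounded below at infinity. It vanishes only at the two centers and at the saddles $(\pm1,0)$, all of which are nondegenerate. Let $\Lambda$ be the set of critical values of $\Psi$, and put $\varphi_1:=\vartheta(\operatorname{dist}(\Psi,\Lambda)/\rho)\,\varphi$. The support of the cutoff has area at most $C\rho^{1/2}$ in each unit square. The first bound follows from the embedding $H^1\subset L^4$ on these squares.

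On trajectories that meet the support of $\varphi_2$ we have $|U|^2\ge\rho/C$. Write a tangent vector transported by the flow as $\alpha_1U+\alpha_2U^\perp/|U|^2$. Since $U$ is itself transported and the flow preserves area, $\alpha_2$ is constant and $|\dot\alpha_1|\le C|\alpha_2|/|U|^2$. The differential of the flow is therefore bounded by $C(1+|t|)/\rho$ on these trajectories. As $\|\nabla\varphi_2\|\le C\rho^{-1}\|\varphi\|_{H^1}$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonlinear}]
Let $S_1:=1+\beta\e^{-2}(a^2-\Delta)^{-1}$. The operator $-DS_1$ is skew-adjoint for the equivalent scalar product $\langle S_1\cdot,\cdot\rangle$. It differs from $L$ by a multiple of $w\mapsto\one_{\{r<1\}}D\phi$, which is compact. Hence the essential growth bound of $e^{tL}$ on $L^2_{\rm odd}$ is at most $0$. In each half-plane $\{\Re\lambda\ge\sigma'\}$ with $\sigma'>0$, the spectrum thus consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup is $O(e^{\sigma't})$ on the complementary spectral subspace \cite[Sections IV.2 and V.3]{EN}.

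By Theorem \ref{spectral}, the largest real part $\sigma$ of an eigenvalue is positive. Let $\lambda$ attain it, with eigenfunction $v$, chosen real if $\lambda$ is real. The spectral projection for $\{\Re\lambda=\sigma\}$ has finite rank. By density it maps some real odd $w_0\in C_c^\infty$ to $\Re v$. Thus, in $L^2$,
\begin{equation}\label{lingrowth}
e^{tL}w_0=\Re(e^{\lambda t}v)+o(e^{\sigma t}),\qquad \|e^{tL}w_0\|\le Ke^{\sigma t},\qquad \|e^{tL}\|\le Ce^{49\sigma t/48}.
\end{equation}

The perturbation $w$ with $w(0)=\mu w_0$ solves
\[
\partial_tw+\nabla^\perp(\Psi+\phi)\cdot\nabla w=\mathcal Cw:=-\{\phi,Q\},\qquad |\mathcal Cw|\le C|\nabla\phi| .
\]
Put $A(t):=\mu e^{\sigma t}$, and suppose that $A\le1$ and $\|w\|_{H^{-1}}\le2KA$ up to time $t$. The transport equation gives $\|w\|\le CA$. Hence $\|\nabla\phi\|_{L^4}\le CA$, and the transport equation then gives $\|w\|_{L^4}\le CA$. In particular $\|w\nabla\phi\|\le CA^2$. Define
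\[
\mathsf r(t):=w(t)-\mu e^{-tD}w_0-\int_0^te^{-(t-t')D}\mathcal Cw(t')\,dt' .
\]
Then $\|\mathsf r\|\le CA$. For $\varphi_2$ as in Lemma \ref{split}, Duhamel's formula gives
\[
\langle\mathsf r(t),\varphi_2\rangle=\int_0^t\big\langle w\nabla^\perp\phi,\nabla e^{(t-t')D}\varphi_2\big\rangle\,dt' .
\]
Choosing $\rho=A(t)^{1/3}$, we obtain $\|\mathsf r\|_{H^{-1}}\le C(\rho^{1/8}A+\rho^{-2}A^2)\le CA^{25/24}$. The difference $w-\mathsf r$ solves $\partial_t(w-\mathsf r)=L(w-\mathsf r)+\mathcal C\mathsf r$, and $\|\mathcal C\mathsf r\|\le C\|\mathsf r\|_{H^{-1}}$. By \eqref{lingrowth},
\begin{equation}\label{approx}
\|w(t)-\mu e^{tL}w_0\|_{H^{-1}}\le CA(t)^{25/24}.
\end{equation}
By continuity, \eqref{approx} holds up to the time $t_\mu$ at which $A$ reaches a sufficiently small constant $A_0$.

It remains to account for translations. Let $q_*:=Q-\beta y\in H^1$. The function $\partial_xq_*$ lies in $\ker L$, and $\partial_yq_*$ is even in $y$. Hence the closure of $\{\Re(e^{it\Im\lambda}v):t\in\R\}$, which is compact, has $H^{-1}$-distance $2b_1>0$ from their span.

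Suppose that $\|q_*+w(t_\mu)-q_*(\cdot-\xi)\|_{H^{-1}}\le b_1A_0$ for some $\xi$. Since $\|q_*-q_*(\cdot-\xi)\|_{H^{-1}}\ge C^{-1}\min(|\xi|,1)$, we get $|\xi|\le CA_0$. It follows that
\[
\|w(t_\mu)+\xi\cdot\nabla q_*\|_{H^{-1}}\le b_1A_0+CA_0^2 .
\]
For small $A_0$ and all small $\mu$, this contradicts \eqref{lingrowth} and \eqref{approx}. Finally, $t_\mu=\sigma^{-1}\log(A_0/\mu)$, and the $H^{-1}$ norm of the potential vorticity is equivalent to the $H^1$ norm of the stream function.
\end{proof}

\end{document}
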